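\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,centernot}
\usepackage[margin=1.1in]{geometry}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\lr}[3]{#2\xleftrightarrow{#1}#3}
\newcommand{\nlr}[3]{#2\overset{#1}{\centernot\longleftrightarrow}#3}

\title{\textbf{\normalsize A SHORT PROOF OF THE PHASE TRANSITION FOR THE VACANT SET\\
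OF RANDOM WALK AND RANDOM INTERLACEMENTS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a series of three articles, Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira proved that the critical parameters $\bar u$, $u_*$ and $u_{**}$ of the vacant set of random interlacements on $\Z^d$, $d\ge3$, coincide. They deduced that the vacant set of the random walk on the torus has a phase transition at $u_*$. We give a short proof of both theorems, at full strength, which uses no result from those articles. Long walks are built by splicing short ones at their intersection points, so no obstacle set is needed. Pivotal boxes are controlled by the Harris and Efron--Stein inequalities, so no multi-scale surgery is needed. The proof also avoids hierarchical bridges, conditional decoupling and the Grimmett--Marstrand theorem.
\end{abstract}

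\tableofcontents

\section{Introduction}

In three or more dimensions the trace of a random walk is a strongly correlated set, and its complement falls apart abruptly as the walk runs. This article gives a short proof of that fact.

Let $d\ge3$, and let $P$ be the law of the simple random walk on $\mathbb T=(\Z/N\Z)^d$ with uniform starting point. For $u>0$, write $\V_N^u$ for the set of sites not visited by time $uN^d$. The study of the components (clusters) of $\V^u_N$ goes back to Benjamini and Sznitman \cite{BS}.

The local limit of $\V_N^u$ is the vacant set $\V^u=\Z^d\setminus\I^u$ of Sznitman's random interlacements \cite{Sz10}. Its law is determined by
\begin{equation}\label{e:law}
\P[K\subset\V^u]=e^{-u\,\mathrm{cap}(K)},\qquad
\mathrm{cap}(K)=\sum_{x\in K}P_x[X_t\notin K\text{ for all }t\ge1],
\end{equation}
for finite $K\subset\Z^d$, where $X$ is a simple random walk started at $x$ under $P_x$. For $v<u$, the set $\I^u$ is the union of $\I^v$ and an independent copy of $\I^{u-v}$. With $B_R=[-R,R]^d\cap\Z^d$, put
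\[
\theta_R(u)=\P[\lr{\V^u}{0}{\partial B_R}],\qquad \theta_\infty=\lim_R\theta_R,\qquad u_*=\sup\{u:\theta_\infty(u)>0\}.
\]
By \cite{Sz10,SS}, one has $0<u_*<\infty$.

\subsection{Main results}
The next two statements are Theorems 1.1 and 1.2 of \cite{RI1}. Only their proof is new. Let $|\cC^u_{\max}|$ be the largest size of a cluster of $\V_N^u$, and let $\cC^u_{\ge t}$ be the collection of its clusters with diameter at least $t$ for the graph distance of $\mathbb T$.

\begin{thm}\label{t:torus}
There is $c=c(d)>0$ such that the following holds, with $t_N=\log^\lambda N$.
\begin{itemize}
\item[i)] For $u>u_*$ there are $C,\lambda$, depending on $d$ and $u$, such that for all $t\ge1$ and $N\ge2$,
\[
P[|\cC^u_{\max}|\ge t]\le Ce^{-(t/t_N)^c}.
\]
\item[ii)] For $0<u<u_*$ and $\eps\in(0,1)$, one has $P[|\cC^u_{\max}|\ge(\theta_\infty(u)-\eps)N^d]\to1$ as $N\to\infty$. Moreover there are $C,\lambda$, depending on $d,u,\eps$, such that for all $t\ge1$ and $N\ge2$,
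\[
P\big[\text{some }\cC,\cC'\in\cC^u_{\ge t}\text{ are not connected in }\V_N^{u(1-\eps)}\big]\le Ce^{-(t/t_N)^c}.
\]
\end{itemize}
\end{thm}

For the infinite-volume statement, let $\mathrm{Exist}(R,u)$ be the event that $\V^u\cap B_R$ has a cluster of diameter at least $R/5$. Let $\mathrm{Unique}(R,u,v)$ be the event that all clusters of $\V^u\cap B_R$ of diameter at least $R/10$ lie in a single cluster of $\V^v\cap B_{2R}$.

\begin{thm}\label{t:main}
There is $c=c(d)>0$ such that the following holds.
\begin{itemize}
\item[i)] For $u>u_*$ there is $C=C(d,u)$ such that $\theta_R(u)\le Ce^{-R^c}$ for all $R\ge1$.
\item[ii)] For $0<v<u<u_*$ there is $C=C(d,u,v)$ such that for all $R\ge1$,
\begin{equation}\label{e:strong}
\P[\mathrm{Exist}(R,u)]\ge1-Ce^{-R^c},\qquad \P[\mathrm{Unique}(R,u,v)]\ge1-Ce^{-R^c}.
\end{equation}
\end{itemize}
\end{thm}

\subsection{Critical parameters and earlier work}
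Let $\bar u$ be the supremum of the levels $s$ such that \eqref{e:strong} holds whenever $0<v<u<s$, and let
\[
u_{**}=\inf\big\{u>0:\ \inf_{r\ge1}\P[\lr{\V^u}{B_r}{\partial B_{2r}}]=0\big\}.
\]
Work of Sznitman \cite{Sz12} and of Popov and Teixeira \cite[Theorem 3.1]{PT} shows that
\begin{equation}\label{e:known}
u_*\le u_{**}<\infty,\quad\text{and}\quad\theta_R(u)\le C(u)e^{-\sqrt R}\ \text{ for all }u>u_{**},\ R\ge1.
\end{equation}
Drewitz, R\'ath and Sapozhnikov \cite{DRS} proved that $\bar u>0$. Theorem~\ref{t:main} says that $\bar u=u_*=u_{**}$. The passage from $\Z^d$ to the torus rests on couplings developed in \cite{TW,CT,PRS}.

The only proof of Theorem~\ref{t:main} that we know of occupies three articles. The first ingredient is a coupling between Poisson clouds of walks of different lengths, valid outside a random obstacle set \cite{RI3}. The second is an interpolation between these clouds, which requires a multi-scale surgery on pivotal regions \cite{RI1}. The third is a proof that \eqref{e:strong} holds once disconnection is unlikely enough, by hierarchical bridges and conditional decoupling \cite{RI2}. The argument also imports from \cite{DGRS} a version of the Grimmett--Marstrand theorem \cite{GM} for models with finite range of dependence. Later, Goswami, Rodriguez and Shulzhenko \cite{GRS} built on Theorem~\ref{t:main} to remove the sprinkling from \eqref{e:strong}. We do not address that refinement.

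\subsection{Discussion of the proof}
We keep the plan of \cite{DGRS,RI1}, which divides the problem into two statements. The first one says that below $u_{**}$ disconnection costs more than any polynomial.

\begin{prop}\label{p:A}
Let $0<\hat u<u_{**}$. Then
\begin{equation}\label{e:nocut}
\text{for every integer }K\ge2,\quad \P[\nlr{\V^{\hat u}}{B_r}{\partial B_{r^K}}]<r^{-K}\ \text{ for infinitely many }r.
\end{equation}
\end{prop}

\begin{prop}\label{p:B}
If $\hat u<u_{**}$ satisfies \eqref{e:nocut}, then \eqref{e:strong} holds for all $0<v<u<\hat u$, with $c=c(d)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The two propositions give \eqref{e:strong} for all $0<v<u<u_{**}$. By Borel--Cantelli, both events in \eqref{e:strong} occur at $R=2^k$ for all large $k$, almost surely. The clusters found at consecutive scales are then connected in $\V^v$, so $\theta_\infty(v)>0$. Hence $u_*=u_{**}$, and \eqref{e:known} gives part i).
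\end{proof}

To prove Proposition~\ref{p:A}, suppose that it fails. Then there is an interval of levels on which connection and disconnection both have polynomial cost. An interpolation in the spirit of Aizenman and Grimmett \cite{AG} carries this interval over to a cloud of walks of one fixed length, where it cannot exist. The simplification comes from four changes in the way this plan is carried out.

\medskip\noindent\textbf{Splicing.}
Through a random point near the end of each walk in a Poisson cloud, run a second walk which reaches that point early in its life. By the soft local time method of \cite{PT}, the second walks are close to a Poisson cloud independent of the first ones. Changing from one walk to the other at the common point produces an exact random walk of about twice the length. This gives inclusions in both directions, at all levels, with no excluded set. A construction of interlacements by repeated joining of finite pieces, with links between the pieces and for a different purpose, appears in \cite{HLPS}.

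\medskip\noindent\textbf{A variance bound in place of surgery.}
Suppose that a box is pivotal, and condition on all walks far from it. The Harris inequality shows that the remaining walks can cheaply complete the connection and can cheaply destroy it. So the conditional variance is not small, and the Efron--Stein inequality produces a single pivotal walk. This is Lemma~\ref{l:piv}, which does the work of \S5.2--\S8 of \cite{RI1}. The use of correlation inequalities to cut and to connect is already in \cite[\S6.2]{RI1}. What we add is the passage through the variance.

\medskip\noindent\textbf{Squaring the number of touches.}
For walks of fixed length we count the places where a set is touched by paths coming from infinity, and we use a midpoint argument. Both ideas are taken from Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}, who treat Bernoulli percolation and create touches one at a time by exploring seeds. We show instead that a small sprinkling squares the expected number of touches.

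\medskip\noindent\textbf{Concentration in place of bridges.}
Suppose that two points at distance $r$ are connected with polynomial probability. An inequality of Talagrand \cite{Ta} shows that, at a slightly lower level, one can very likely connect them by deleting $O(\log r)$ walks. We can therefore condition on the whole configuration and run the halving argument of Benjamini and Tassion \cite{BT}, which is also the frame of \cite{DGRS,RI2}. This yields Proposition~\ref{p:B}.

\subsection{Organization}
Section~\ref{s:prelim} contains three elementary lemmas and derives Theorem~\ref{t:torus} from Theorem~\ref{t:main}. Section~\ref{s:coupling} constructs the couplings. Section~\ref{s:interp} performs the interpolation and reduces Proposition~\ref{p:A} to a statement about walks of fixed length, which is proved in Section~\ref{s:fixed}. Section~\ref{s:strong} proves Proposition~\ref{p:B}.

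Besides textbook tools, the proof of Theorem~\ref{t:main} quotes \eqref{e:known}, a fact about boundaries in $\Z^d$, the basic soft local time lemma, the OSSS inequality and a calculus lemma from \cite{DRT}. Each is stated where it is used. The letters $c,C$ denote positive constants whose value may change. They depend only on $d$ unless we say otherwise. All levels in Sections~\ref{s:coupling}--\ref{s:strong} are bounded in terms of $u_{**}$, hence in terms of $d$.

\section{Notation and preliminaries}\label{s:prelim}

Distances and diameters in $\Z^d$ refer to the supremum norm $|\cdot|$. We write $B(x,r)=x+B_r$ and $\partial B(x,r)=\{y:|y-x|=r\}$. A path is a nearest-neighbor sequence of sites, and we often identify it with its range. Two sets are connected in $\V$ if some path in $\V$ meets both.

\subsection{Three lemmas}
The first lemma is a standard reflection argument; compare \cite[Lemma 3.4]{DGRS}. Set $C_0=4d^2$.

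\begin{lem}\label{l:two}
Let $\V\subset\Z^d$ be positively associated and invariant in law under lattice symmetries. Suppose that $\P[\lr{\V}{0}{\partial B_n}]\ge\kappa n^{-d}$ for some $\kappa>0$ and all $n\ge1$. Then for $r\ge C(\kappa)$ and $x,y\in B_r$,
\[
\P[\lr{\V\cap B_{2r}}{x}{y}]\ge r^{-C_0}.
\]
\end{lem}

\begin{proof}
By symmetry and a union bound, some $z$ with $z_1=n$ is connected to $0$ in $\V\cap B_n$ with probability at least $c\kappa n^{1-2d}$. Reflect in the hyperplane $\{x_1=n\}$ and use positive association. Then $0$ and $2ne_1$ are connected inside $B_n\cup B(2ne_1,n)$ with probability at least $c\kappa^2n^{2-4d}$. Now go from $x$ to $y$ one coordinate at a time, using at most $d$ such moves with $n\le r$ and at most $d$ unit steps.
\end{proof}

By a union bound over $B_n$, the hypothesis holds for $\V^u$ when $u<u_{**}$. Positive association of $\V^u$ follows from the Harris inequality and \eqref{e:limit} below.

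The second lemma is a case of Talagrand's inequalities on the two-point space \cite[\S2.3]{Ta}. Let $\P_p$ be the Bernoulli product measure on $\{0,1\}^n$. For a decreasing event $A$, let $D_A(\omega)$ be the least number of ones of $\omega$ that must be changed to zeros in order to reach $A$.

\begin{lem}\label{l:tal}
If $0<p\le p'<1$ and $A\ne\emptyset$ is decreasing, then $\P_{p'}[A]\,\E_p[(p'/p)^{D_A}]\le1$.
\end{lem}

\begin{proof}
Put $\gamma=p'/p$ and use induction on $n$, the case $n=0$ being trivial. Let $A_0\supset A_1$ be the sections of $A$ along the last coordinate, and write $\P_{p'}[A_1]=(1-s)\P_{p'}[A_0]$ with $s\in[0,1]$. We have $D_A(\cdot,0)=D_{A_0}$ and $D_A(\cdot,1)=\min\{D_{A_1},1+D_{A_0}\}$. So the product in question is at most
\[
(1-p's)\big(1-p+p\min\{(1-s)^{-1},\gamma\}\big)\le(1-p's)(1+p\gamma s)\le1.\qedhere
\]
\end{proof}

The third lemma is a Peierls estimate. A random set is $10$-dependent if its restrictions to any two sets at distance greater than $10$ are independent.

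\begin{lem}\label{l:peierls}
There is $\eps_0>0$ with the following property. Let $G\subset\Z^d$ be $10$-dependent, with $\P[z\notin G]\le\eps_0$ for all $z$, and let $M,\ell\ge1$ be integers. With probability at least $1-CM^de^{-\ell}$, for all connected sets $S,S'$ of diameter at least $\ell$ and every path $\Gamma\subset B_M$ from $S$ to $S'$, there is a path in $G$ from $S$ to $S'$ which stays within distance $\ell$ of $\Gamma$.
\end{lem}

\begin{proof}
Call $x,y$ $*$-neighbors if $|x-y|=1$. By counting $*$-paths, with the stated probability every $*$-cluster $D$ of $G^c$ that meets $B_M$ has diameter less than $\ell$. Let $\hat D$ be the complement of the infinite component of $D^c$. The $*$-neighbors of $D$ outside $\hat D$ belong to $G$ and form a connected set \cite{Ti}. If $\Gamma$ meets $D$, replace the part of $\Gamma$ between its first and last visits to $\hat D$ by a path in this set. This also works if $\Gamma$ starts or ends in $\hat D$, because $S$ and $S'$ are not contained in $\hat D$. Repeat until no site of $G^c$ is left.
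\end{proof}

\subsection{The walk on the torus}
We use the following coupling; see \cite[Section 5]{PRS}, and \cite[Theorem 4.1]{CT} for the original version at one level. Let $0<v<u$ and $\eps\in(0,1)$. Let $Q$ be a box of side at most $(1-\eps)N$, identified with its projection to $\mathbb T$. The walk and the interlacements can be coupled so that
\begin{equation}\label{e:toruscoup}
\V^{s(1+\eps)}\cap Q\subset\V_N^s\cap Q\subset\V^{s(1-\eps)}\quad\text{for }s\in\{u,v\},
\end{equation}
outside an event of probability $C(u,v,\eps)e^{-N^c}$. The deduction below is the usual one, as in \cite[\S2.3]{RI1}.

\begin{proof}[Proof of Theorem~\ref{t:torus}]
Here $C$ may depend on $u$ and $\eps$. For both tail bounds it suffices to obtain the estimate $CN^de^{-t^c}$ for $t\ge C$. Indeed, the factor $N^d$ is absorbed when $t\ge\log^\lambda N$ and $\lambda$ is large, and the bounds are trivial for smaller $t$.

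Let $u>u_*$ and $t\le N^d$. A cluster with at least $t$ sites joins some $x$ to $\partial B(x,\lfloor t^{1/d}/4\rfloor)$. So \eqref{e:toruscoup}, Theorem~\ref{t:main}~i) and a union bound over $x$ give part i).

Let $u<u_*$ and $t\le dN$, and put $R=\lfloor t/(100d)\rfloor$. Use \eqref{e:toruscoup}, with a much smaller $\eps$, and Theorem~\ref{t:main}~ii). With probability at least $1-CN^de^{-t^c}$, the analogues of $\mathrm{Exist}(R,u)$ and $\mathrm{Unique}(2R,u,u(1-\eps))$ hold around every site of $\mathbb T$. The clusters provided by $\mathrm{Exist}$ at neighboring sites are then connected in $\V_N^{u(1-\eps)}$, and every member of $\cC^u_{\ge t}$ is connected to them. This gives the second claim of ii).

For the first claim, recall that $\theta_\infty$ is continuous on $[0,u_*)$ \cite{Te} and that $\V^u$ is ergodic under translations \cite{Sz10}. Choose $u<u'<u''<u_*$ with $\theta_\infty(u'')>\theta_\infty(u)-\eps/2$. Apply the ergodic theorem to the infinite clusters of $\V^{u''}$, and then \eqref{e:toruscoup} in a box that nearly fills $\mathbb T$. With probability tending to one, at least $(\theta_\infty(u)-\eps)N^d$ sites belong to members of $\cC^{u'}_{\ge\sqrt N}$. By the second claim, with probability tending to one they all lie in one cluster of $\V_N^u$.
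\end{proof}

\section{The models $\I(\mu)$ and couplings}\label{s:coupling}

\subsection{Setup and statements}
Let $\mu$ be a measure on paths of bounded length. We write $\I(\mu)$ for the union of the paths in a Poisson process of intensity $\mu$, and $\V(\mu)$ for its complement. A path is \emph{active} if it occurs in the process. Distinct paths $w$ are active independently, with probabilities $p_w=1-e^{-\mu(w)}$. Thus we are on a Bernoulli product space.

Let $\pi$ be a finitely supported law on the positive integers, with mean $\bar\pi$. Let $P_x^\pi$ be the law of a walk from $x$ whose number of steps is chosen independently with law $\pi$, and put
\[
\nu_\pi=\frac1{\bar\pi}\sum_{x\in\Z^d}P_x^\pi,\qquad\I_\pi^u=\I(u\nu_\pi),\qquad\V^u_\pi=\V(u\nu_\pi).
\]
Different levels $u$ are coupled by independent increments, as for $\I^u$. When $\pi$ is the point mass at $L$ we write $\I^u_L$ and $\V_L^u$. Decomposing at the first visit to a finite set $K$ and reversing time gives
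\begin{equation}\label{e:hit}
\nu_\pi(\text{paths meeting }K)=\frac1{\bar\pi}\sum_T\pi(T)\sum_{t=0}^T\sum_{x\in K}P_x[X_1,\dots,X_t\notin K].
\end{equation}
This tends to $\mathrm{cap}(K)$ as the lengths grow. By \eqref{e:law} and inclusion--exclusion,
\begin{equation}\label{e:limit}
\I^u_\pi\to\I^u\text{ in law on every finite set, as }\min\mathrm{supp}\,\pi\to\infty.
\end{equation}

For the rest of this section $L\ge C$ is an integer and $m=\lceil L^{0.9}\rceil$. We say that $\pi$ has \emph{scale} $L$ if it is supported in $[L/2+L^{0.95},\,2L-L^{0.95}]$. For such $\pi$, let
\[
\pi^\pm\ \text{ be the law of }\ T+T'\pm2m-V,
\]
where $T,T'$ have law $\pi$, $V$ is uniform on $\{1,\dots,m\}$, and all three are independent. The margin $L^{0.95}$ ensures that $\pi^+$ and $\pi^-$ have scale $2L$.

For random sets $X,Y$ we write $X\sqsubset_LY$ if, for every box $B$ of radius $R\ge1$, they can be coupled so that $X\cap B\subset Y$ outside an event of probability $CR^de^{-L^c}$. The interpolation needs a local form of this relation.

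\begin{defn}\label{d:local}
We write $\mu\prec_L\mu'$ if there are measures $\mu_x^0,\mu_x^1$, for $x\in L\Z^d$, carried by paths in $B(x,10L)$ with at most $5L$ steps, such that:
\begin{itemize}
\item[a)] $\mu\le\sum_x\mu_x^0$ and $\sum_x\mu_x^1\le\mu'$;
\item[b)] for every $x$ and $t\in[1,2]$, there is a coupling in which $\I(t\mu_x^0)\subset\I(t\mu_x^1)$ with probability at least $1-e^{-L^c}$.
\end{itemize}
\end{defn}

For $\sigma\in\{0,1\}^{L\Z^d}$, set $\mu^\sigma=\sum_x\mu_x^{\sigma_x}$. Using the couplings in b) independently for different $x$, we get
\begin{equation}\label{e:hybrid}
\I(t\mu)\sqsubset_L\I(t\mu^\sigma)\sqsubset_L\I(t\mu')\qquad\text{for all }\sigma\text{ and }t\in[1,2].
\end{equation}

\begin{prop}\label{p:step}
If $\pi$ has scale $L$ and $\delta=CL^{-0.1}$, then
\[
u\nu_{\pi^-}\prec_L(u+\delta)\nu_\pi\qquad\text{and}\qquad u\nu_\pi\prec_L(u+\delta)\nu_{\pi^+}.
\]
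\end{prop}

Iteration leads to the next theorem. Its second part treats two levels at once, as the event $\mathrm{Unique}$ requires.

\begin{thm}\label{t:coupling}
Let $\pi$ have scale $L$ and let $\delta=L^{-c}$.
\begin{itemize}
\item[i)] One has $\I^u\sqsubset_L\I_\pi^{u+\delta}$ and $\I^u_\pi\sqsubset_L\I^{u+\delta}$.
\item[ii)] Let $\pi_0=\pi$ and $\pi_{k+1}=\pi_k^-$, and set $\I^u_{\pi_\infty}=\I^u$. Let $0\le k\le\infty$ and $\delta\le v\le u$. The pairs $(\I_\pi^v,\I_\pi^u)$ and $(\I_{\pi_k}^{v-\delta},\I_{\pi_k}^{u+\delta})$ can be coupled so that
\[
\I_{\pi_k}^{v-\delta}\subset\I_\pi^v\subset\I_\pi^u\subset\I_{\pi_k}^{u+\delta}\quad\text{in }B_R,
\]
outside an event of probability $CR^de^{-L^c}$.
\end{itemize}
\end{thm}

\subsection{Hosts and guests}
Let $\lambda\le C/L$ and $\eps\in[L^{-1.1},2L^{-1.1}]$. At each site of $[0,L)^d$, start a Poisson number, with mean $\lambda$, of independent \emph{hosts}. A host first draws some marks, from a law which does not depend on the site. The marks determine integers $h\ge0$ and $T$ with $h+m\le T\le5L$. The host then performs a simple random walk $\alpha$ with $T$ steps.

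Independently, each host receives a \emph{guest}. Draw a length $T'$ from a fixed law $\pi'$ on $[3m,2L]$. Draw $(I,J)$ uniformly from a fixed subset of $\{1,\dots,m\}\times\{1,\dots,3m\}$ with $m^2$ elements. The guest is a path $\beta$ with $T'$ steps such that
\[
\beta(J)=\alpha(h+I),
\]
made of two independent walks which run backward and forward from that point.

Let $\nu$ be the restriction of $\sum_yP_y^{\pi'}$ to paths in $B_{10L}$. Given its host, a guest has density
\[
g(\alpha,\beta)=\P[\alpha(h+I)=\beta(J)]\le1
\]
with respect to $\nu$, where the probability is over $(I,J)$ only. Let $\Lambda$ be the intensity of the hosts, and put $\bar G(\beta)=\int g(\alpha,\beta)\Lambda(d\alpha)$. Counting measure is invariant for the walk. Hence
\begin{equation}\label{e:sum}
\text{the translates of $\bar G$ by $L\Z^d$ add up to the constant $\lambda$.}
\end{equation}

\begin{lem}\label{l:guest}
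Let $\cB$ be the point process of guests. On an extension of the probability space there are Poisson processes $\cB^-,\cB^+,\cZ$, with intensities $(\bar G-\eps)_+\nu$, $(\bar G+\eps)\nu$ and $2\eps\nu$, such that $\cB^\pm$ are independent of the hosts, $\cZ$ is independent of the hosts and guests together, and
\[
\P[\cB^-\le\cB\le\cB^+\le\cB+\cZ]\ge1-e^{-L^c}.
\]
\end{lem}

\begin{proof}
Take a Poisson process $\eta$ of pairs $(\beta,s)$, $s>0$, with intensity $\nu\otimes ds$, independent of the hosts $\alpha_1,\alpha_2,\dots$. Start from the zero function. For each $i$ in turn, add $\xi_ig(\alpha_i,\cdot)$ to it, where $\xi_i$ is the least number for which the graph reaches a new point $(\beta_i,s_i)$ of $\eta$. Call the final function
\[
G=\sum_i\xi_i\,g(\alpha_i,\cdot).
\]
The soft local time lemma \cite[Section 4]{PT} states the following. Given the hosts, the $\xi_i$ are standard exponential, $\beta_i$ has density $g(\alpha_i,\cdot)$, the unused points, shifted to $(\beta,s-G(\beta))$, form a copy $\eta'$ of $\eta$, and all these objects are independent.

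We take the $\beta_i$ as guests, and sample their indices $(I,J)$ conditionally on host and guest. Let $\cB^\pm$ consist of the points of $\eta$ with $s\le\bar G(\beta)\pm\eps$. Let $\cZ$ consist of the points of $\eta'$ of height at most $2\eps$. The laws and the independence are as claimed. The inequalities hold as soon as
\begin{equation}\label{e:good}
|G(\beta)-\bar G(\beta)|\le\eps\ \text{ for every guest and every point of $\eta'$ of height at most $1$.}
\end{equation}

We first show that the summands of $G$ are small. Let $N$ count the pairs of times in $[0,3m]$ at which two independent walks, with arbitrary starting points, are at the same site. We recall the classical moment bound for $N$; see \cite{Ch}. Put $H(x)=\sum_{t\le3m}P_0[X_t=x]$, so that $\|H\|_2^2=\sum_{s,t\le3m}P_0[X_{s+t}=0]\le C\sqrt m$. Let $\phi(x_1,\dots,x_k)$ be the expected product of the numbers of visits of one walk to $x_1,\dots,x_k$. Summing over the order of the visits gives $\|\phi\|_2\le k!\|H\|_2^k$. By Cauchy--Schwarz, $\E[N^k]\le(k!)^2(C\sqrt m)^k$.

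Apply this to $\alpha(h+\cdot)$ and $\beta$, for which $g\le m^{-2}N$. If $\alpha$, $\beta$ and a standard exponential $\xi$ are independent, then $\E[(\xi g)^k]\le(Ck^3L^{-1.35})^k$. Take $b=L^{-1.3}$ and $k=\lceil L^{0.01}\rceil$. Since $\Lambda$ and $\nu$ have mass at most $CL^d$,
\begin{equation}\label{e:large}
\iint\E[\xi g(\alpha,\beta);\,\xi g(\alpha,\beta)>b]\,\Lambda(d\alpha)\nu(d\beta)\le CL^{2d}(Ck^3L^{-0.05})^k\le e^{-L^c}.
\end{equation}

For fixed $\beta$, the variable $G(\beta)$ is a Poisson sum with mean $\bar G(\beta)\le\lambda$. By Bernstein's inequality, the sum of its terms of size at most $b$ deviates from its mean by more than $\eps/4$ with probability at most $2\exp(-c\eps^2L/b)\le2\exp(-cL^{0.1})$. Markov's inequality and \eqref{e:large} take care of the other terms. Therefore
\begin{equation}\label{e:conc}
\int\P[|G(\beta)-\bar G(\beta)|>\eps/2]\,\nu(d\beta)\le e^{-L^c}.
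\end{equation}
This bounds the expected number of points of $\eta'$ that violate \eqref{e:good}. By Mecke's formula, the expected number of guests that violate it is
\[
\iint g(\alpha,\beta)\,\P[|G(\beta)+\xi g(\alpha,\beta)-\bar G(\beta)|>\eps]\,\Lambda(d\alpha)\nu(d\beta).
\]
This is at most $e^{-L^c}$ by \eqref{e:large} and \eqref{e:conc}, because $g\le1$ and $b\le\eps/2$.
\end{proof}

\subsection{Splicing}
We apply Lemma~\ref{l:guest} in each block $x+[0,L)^d$, $x\in L\Z^d$. Any path is contained in at most $C$ of the boxes $B(x,10L)$.

\begin{proof}[Proof of Proposition~\ref{p:step}]
Let $\eps=L^{-1.1}$. Give hosts and guests lengths $T,T'$ with law $\pi$. Take $h=T-2m$ and $(I,J)=(U,U+V)$, with $U,V$ independent and uniform on $\{1,\dots,m\}$. The \emph{spliced path} follows the host up to time $h+U$ and then follows the guest from time $U+V$ onward. Given $(T,T',U,V)$, it is a simple random walk with $T+T'-2m-V$ steps. So the spliced paths form a Poisson process with length law $\pi^-$.

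For the first relation, take $\lambda=u/\overline{\pi^-}$. Let $\mu_x^0$ be the intensity of the spliced paths of block $x$, and let $\mu_x^1$ be the sum of the intensities of the hosts and of $\cB^+$. By \eqref{e:sum},
\[
\sum_x\mu_x^0=u\nu_{\pi^-},\qquad u\nu_\pi\le\sum_x\mu_x^1\le(2\lambda+C\eps)\bar\pi\,\nu_\pi\le(u+\delta)\nu_\pi.
\]
The hosts and $\cB^+$ are independent, and they cover the spliced paths when $\cB\le\cB^+$. So Lemma~\ref{l:guest}, applied with $t\lambda$ and $t\eps$, gives condition b).

For the second relation, add $2m$ to the lengths of all hosts and guests. The spliced paths now have length law $\pi^+$. Let $\mu_x^1$ be their intensity. They cover the hosts deprived of their last $2m$ steps, and the guests deprived of their first $2m$ steps. Let $\mu_x^0$ be the total intensity of the hosts and of $\cB^-$, trimmed in this way. Condition b) again follows from Lemma~\ref{l:guest}. Moreover
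\[
\sum_x\mu_x^0\ge(2\lambda-C\eps)\bar\pi\,\nu_\pi,\qquad\sum_x\mu^1_x=\lambda\overline{\pi^+}\,\nu_{\pi^+}.
\]
Choosing $\lambda$ with $(2\lambda-C\eps)\bar\pi=u$ gives condition a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:coupling}]
For i), apply Proposition~\ref{p:step} and \eqref{e:hybrid} along $\pi,\pi^-,\pi^{--},\dots$ and along $\pi,\pi^+,\pi^{++},\dots$. The errors in level and in probability are summable over the scales $2^kL$. Then use \eqref{e:limit}.

For ii), we first prove the following. Given a level $s$, there are $\delta_1,\delta_2\in[0,L^{-c}]$ and a coupling of $X\sim\I^s_{\pi_k}$, $Y\sim\I_\pi^{s+\delta_1}$ and $Z\sim\I^{\delta_2}$ such that
\begin{equation}\label{e:nested}
Z\text{ is independent of }X,\quad\text{and}\quad X\subset Y\subset X\cup Z\text{ in }B_R
\end{equation}
outside an event of probability $CR^de^{-L^c}$.

Let $k=1$, and perform the first construction above independently in all blocks. Let $X$ be the trace of the spliced paths. Let $Y$ be the trace of the hosts, the processes $\cB^+$, and an independent Poisson process which brings the total intensity up to $(s+CL^{-0.1})\nu_\pi$. When the inequalities of Lemma~\ref{l:guest} hold, $X\subset Y$, and $Y\setminus X$ is covered by three families: the added process, the processes $\cZ$, and the ends of hosts and guests discarded in the splicing. The first two have intensity at most $CL^{-0.1}\nu_\pi$ and are independent of all hosts and guests.

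To handle the third family, regard each spliced path $w$ as a host with marks $(T,T',V)$ and the same $h$. Its length does not involve $U$, so $U$ is uniform and independent of this marked host. Given also $U$, the two discarded ends are independent walks from $w(h+U)$ with at most $2m$ steps each. Extend them to $J$ and $5m-J$ steps, with $J$ independent and uniform on $\{2m+1,\dots,3m\}$. The result is a guest of $w$ of length $5m$. Apply Lemma~\ref{l:guest} again, sampling its processes conditionally on these new hosts and guests only. Up to the allowed error, the discarded ends are covered by a Poisson cloud of walks of length $5m$ and level at most $Cm/L$, independent of $X$ and of the first two families. By i), the three families can be covered in $B_R$ by a copy $Z$ of $\I^{\delta_2}$, sampled conditionally on these families only. This proves \eqref{e:nested} for $k=1$.

For finite $k$, go from $\pi_k$ down to $\pi_0$, at each step sampling the new pair $(Y,Z)$ conditionally on the current set only. Each new $Z$ is then independent of all earlier sets. So the union of the sets $Z$ is an interlacement set independent of $X$, and \eqref{e:nested} follows by summing the errors. The case $k=\infty$ follows from \eqref{e:limit} by taking a subsequential limit of these couplings in $B_R$.

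Finally, choose $\delta=L^{-c}$ with $c$ small enough, and take $s=v-\delta$. Add independent increments to $Y$ to reach the levels $v$ and $u$, and let $W$ be the union of these increments. By i), $Z\cup W\sqsubset_L\I_{\pi_k}^{u-v+2\delta}$. Sample a covering set $W'$ with this law conditionally on $Z\cup W$ only. It is independent of $X$, so $(X,X\cup W')$ is the required pair.
\end{proof}

\section{Interpolation}\label{s:interp}

In this section $R\ge2r$, and $A$ is the collection of sets in which $B_r$ is connected to $\partial B_R$.

\subsection{Pivotal boxes and pivotal walks}
For $\V=\V(\mu)$, a box $B$ and a path $w$, put
\[
\Piv(B)=\{\V\cup B\in A,\ \V\setminus B\notin A\},\qquad\Inf_w(\mu)=p_w(1-p_w)\,\P[w\text{ is pivotal}],
\]
where $w$ is pivotal if switching its state changes whether $\V\in A$. Since $p_w\le\mu(w)$, Russo's formula gives
\begin{equation}\label{e:russo}
-t\frac d{dt}\P[\V(t\mu)\in A]\ge\sum_w\Inf_w(t\mu).
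\end{equation}

\begin{lem}\label{l:piv}
Let $\rho<M<(R-r)/2$ and $B=B(x,\rho)$. Suppose that for some $q>0$ and all $y,z\in B(x,\rho+1)$,
\begin{equation}\label{e:cheap}
\P[\nlr{\V}{B}{\partial B(x,M)}]\ge q\qquad\text{and}\qquad\P[\lr{\V\cap B(x,M)}{y}{z}]\ge q.
\end{equation}
Then
\[
\P[\Piv(B)]\le\frac{2|B_{\rho+1}|^2}{q}\sum_{w\text{ meeting }B(x,M)}\Inf_w(\mu).
\]
\end{lem}

\begin{proof}
Let $\mathcal F$ be generated by the states of the paths that avoid $B(x,M)$. Put $a=\P[\V\in A\,|\,\mathcal F]$ and $f=\P[\Piv(B)\,|\,\mathcal F]$. Given $\mathcal F$ we still have a product measure, and the events in \eqref{e:cheap} are independent of $\mathcal F$.

Every path from $B_r$ to $\partial B_R$ has diameter greater than $2M$. So if $\V\setminus B\notin A$ and $B$ is not connected to $\partial B(x,M)$, then $\V\notin A$. Both events are decreasing in $\V$, and the Harris inequality gives
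\[
1-a\ge qf.
\]

Let $E_{yz}$ be the event that $y$ lies in $B_r$ or is connected to it, and that $z$ lies in $\partial B_R$ or is connected to it. On $\Piv(B)$, take a path in $\V\cup B$ from $B_r$ to $\partial B_R$ and look at its first and last visits to $B$. This shows that $E_{yz}$ occurs for some $y,z\in B(x,\rho+1)$. If $E_{yz}$ occurs and $y$ is connected to $z$, then $\V\in A$. Both events are increasing in $\V$, so the most likely pair $y,z$ gives
\[
a\ge qf/|B_{\rho+1}|^2.
\]

Hence $a(1-a)\ge qf/(2|B_{\rho+1}|^2)$. On the other hand, the Efron--Stein inequality gives
\[
a(1-a)\le\sum_{w\text{ meeting }B(x,M)}p_w(1-p_w)\,\P[w\text{ is pivotal}\,|\,\mathcal F].
\]
Take expectations.
\end{proof}

\subsection{Comparison with walks of fixed length}
In the next statement $L$ is fixed while $R$ is arbitrary. The coupling alone would require $R\le e^{L^c}$.

\begin{prop}\label{p:compare}
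Let $0<u_1<u_2<u_{**}$ and $\eta>0$. Suppose that for some integer $K\ge2$,
\begin{equation}\label{e:cut}
\P[\nlr{\V^{u_1}}{B_\rho}{\partial B_{\rho^K}}]\ge\rho^{-K}\quad\text{for all large }\rho.
\end{equation}
Then there is $L$ such that for all $u\in[u_1+\eta,u_2-\eta]$ and $R\ge2r$,
\[
\P[\V^{u+\eta}\in A]-Ce^{-R^c}\le\P[\V^u_L\in A]\le\P[\V^{u-\eta}\in A]+Ce^{-R^c},
\]
with $c,C$ depending on $K$.
\end{prop}

\begin{proof}
Constants may depend on $K$. Let $L$ be large, and let $\mu\prec_L\mu'$ be either relation of Proposition~\ref{p:step}, at a level in $[u_1+\eta/2,u_2-\eta/2]$. Put $\rho=10L$ and $M=\rho^K$. We claim that
\begin{equation}\label{e:onestep}
\P[\V((1+L^{-1})\mu')\in A]\le\P[\V(\mu)\in A]+CR^de^{-L^c}1_{\{R\le4M\}}.
\end{equation}
If $R\le4M$, this follows from \eqref{e:hybrid}. So let $R>4M$. For $s\in[0,1]$ and $t\in[1,1+L^{-1}]$, define
\[
\Phi(s,t)=\P[\V(t\mu^\sigma)\in A],
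\]
where the $\sigma_x$ are independent Bernoulli variables of parameter $s$.

Compare $\sigma_x=0$ with $\sigma_x=1$ through the coupling of Definition~\ref{d:local}, keeping all other blocks fixed. The change can create a connection only if the coupling fails and $\Piv(B(x,\rho))$ occurs. The last event depends only on the other blocks. Therefore
\[
\partial_s\Phi\le e^{-L^c}\sum_{x\in L\Z^d}\P[\Piv(B(x,\rho))].
\]

By \eqref{e:hybrid} and Theorem~\ref{t:coupling}~i), we have $\I^{u_1}\sqsubset_L\I(t\mu^\sigma)\sqsubset_L\I^{u_2}$ for every fixed $\sigma$. So \eqref{e:cut} and Lemma~\ref{l:two} give \eqref{e:cheap} for $\V(t\mu^\sigma)$ at every $x$, with $q=L^{-C}$. Each path meets at most $L^C$ of the boxes $B(x,M)$. We apply Lemma~\ref{l:piv} and \eqref{e:russo} and then average over $\sigma$, to obtain
\[
\partial_s\Phi\le-\kappa\,t\,\partial_t\Phi,\qquad\kappa=L^Ce^{-L^c}.
\]
Here $e^\kappa\le1+L^{-1}$. Thus $s\mapsto\Phi(s,e^{\kappa s})$ is nonincreasing on $[0,1]$. With condition a) of Definition~\ref{d:local}, this proves \eqref{e:onestep}.

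One use of \eqref{e:onestep} changes the level by at most $CL^{-0.1}$. Over the scales $2^kL$, $k\ge0$, these changes add up to less than $\eta/2$. The additive errors occur only when $2^kL\ge cR^{1/K}$, so they add up to at most $Ce^{-R^c}$. Let $\pi$ be the point mass at $L$. Chaining \eqref{e:onestep} along $\pi,\pi^+,\pi^{++},\dots$ and using \eqref{e:limit} gives the lower bound. Chaining it along $\pi,\pi^-,\pi^{--},\dots$ gives the upper bound.
\end{proof}

The remaining input is proved in the next section.

\begin{prop}\label{p:fixed}
Let $L\ge1$ and $0<v<u$. Suppose that $\liminf_r\P[\lr{\V_L^u}{B_r}{\partial B_{2r}}]>0$. Then for every $K$,
\[
\liminf_r\,r^K\,\P[\nlr{\V^v_L}{B_r}{\infty}]=0.
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p:A}]
If \eqref{e:nocut} fails, then \eqref{e:cut} holds with $u_1=\hat u$ and some $K$. Choose $\eta>0$ with $u_2=u_1+3\eta<u_{**}$, and take $L$ from Proposition~\ref{p:compare}. The lower bound there shows that $u=u_1+2\eta$ satisfies the hypothesis of Proposition~\ref{p:fixed}. The upper bound, at $v=u_1+\eta$ and with $R=r^K$, gives $\P[\nlr{\V^v_L}{B_r}{\infty}]\ge r^{-K}/2$ for all large $r$. This contradicts Proposition~\ref{p:fixed}.
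\end{proof}

\section{Walks of fixed length}\label{s:fixed}

We work under the hypothesis of Proposition~\ref{p:fixed}. In this section constants may depend on $L,u,v$.

\subsection{Percolation}
The first step is the argument of Duminil-Copin, Raoufi and Tassion \cite{DRT}.

\begin{lem}\label{l:osss}
The set $\V^t_L$ percolates for every $t\in[v,u)$.
\end{lem}

\begin{proof}
For $t\in[v,2u]$, let $f_n(t)=\P[\lr{\V_L^t}{0}{\partial B_n}]$ and $S_n=\sum_{k=0}^{n-1}f_k$. Note that $f_0\ge c$ and $1-f_n\ge c$. The OSSS inequality \cite{OSSS} states that $f_n(1-f_n)\le2\sum_w\delta_w\Inf_w$, where $\delta_w$ is the probability that an algorithm deciding the event queries the state of $w$. Choose $k$ uniformly in $\{1,\dots,n\}$ and explore the vacant clusters of $\partial B_k$ inside $B_n$, testing a site by querying all paths through it. A site $x$ is connected to $\partial B_k$ with probability at most $f_{|k-|x||}$, so $\delta_w\le CS_n/n$. With \eqref{e:russo} we get
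\[
-f_n'\ge c\,\frac n{S_n}\,f_n.
\]
By \cite[Lemma 3.1]{DRT}, a convergent sequence of decreasing differentiable functions with values in $[0,1]$ that satisfies this inequality has a threshold $t_c$: it decays exponentially in $n$ for $t>t_c$, and has a positive limit for $t<t_c$. The hypothesis excludes exponential decay at $t=u$. So $t_c\ge u$.
\end{proof}

\subsection{Links and touches}
Fix $v<u'<u''<u$. Let $\theta=\P[\lr{\V_L^{u'}}{0}{\infty}]>0$ and $\rho=L+2$. A \emph{link} is a pair of distinct sites at distance at most $\rho$. Under $\P_p$, let $\omega$ be the graph formed by the lattice edges with both ends in $\V^{u'}_L$, together with each link independently with probability $p$. The Harris inequality applies to $\omega$.

There is $\bar p\in(0,1)$ such that
\begin{equation}\label{e:dom}
\P[\nlr{\V_L^v}{B_r}{\infty}]\le\P_{\bar p}[\nlr{\omega}{B_r}{\infty}]\quad\text{for all }r.
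\end{equation}
To see this, fix a shortest lattice path $\gamma_e$ between the ends of each link $e$. For every pair $(w,e)$, where $w$ is a path with $L$ steps meeting $\gamma_e$, toss an independent coin with a small success probability. Deactivate $w$ if one of its coins succeeds, and open $e$ if all of its coins succeed. Each $w$ and each $e$ has boundedly many coins. So the links open independently with probability bounded below, and the paths which remain active dominate those active at level $v$. If $e$ is open then $\gamma_e$ has become vacant, which proves \eqref{e:dom}.

For $S\subset\Z^d$, let $N(S)$ be the set of sites outside $S$ within distance $\rho$ of $S$. Let $\omega^S$ consist of the links of $\omega$ with no end in $S$, and of the lattice edges of $\omega$ with both ends at distance at least $\rho$ from $S$. Clearly $(\omega^S)^O=\omega^{S\cup O}$. The cluster of a set is understood to contain that set. We use two facts.
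\begin{itemize}
\item[(F1)] The event that the cluster of a given set in $\omega^O$ equals $S$ is independent of $\omega^S$.
\item[(F2)] A path of $\omega^S$ from a site outside $O$ to $O$ visits $N(O)$ before $O$. Up to its first such visit, it is a path of $\omega^{S\cup O}$.
\end{itemize}
Indeed, the event in (F1) depends only on links with an end in $S$ and on walks that come within distance $1$ of $S$, and such walks cannot reach distance $\rho$. Fact (F2) holds because links have length at most $\rho$ and lattice edges have length $1$. We also use Russo's formula in the form
\begin{equation}\label{e:russo2}
\frac d{dp}\E_p[F]\ge\sum_{\text{links }e}\E_p[F(\omega\cup\{e\})-F(\omega)],
\end{equation}
for bounded increasing $F$ depending on finitely many links.

The expected number of \emph{touches} of a finite set $S$ is
\[
\varphi_p(S)=\sum_{y\in N(S)}\P_p[\lr{\omega^S}{y}{\infty}].
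\]
Let $\psi_p(\ell)$ be the infimum of $\varphi_p(S)$ over finite sets $S$ of diameter at least $\ell$ that are connected by steps of length at most $\rho$. It is nondecreasing in $p$ and $\ell$. Taking a segment for $S$ shows that $\psi_p(\ell)\le C\ell$.

\begin{lem}\label{l:start}
One has $\psi_0(\ell)\to\infty$ as $\ell\to\infty$.
\end{lem}

\begin{proof}
Let $p=0$, and let $W$ be the set of sites counted by $\varphi_0(S)$. If the walks added between the levels $u'$ and $u''$ cover $W$, then $S$ is not connected to infinity in $\V_L^{u''}$. By the Harris and Jensen inequalities,
\[
\P[\nlr{\V_L^{u''}}{S}{\infty}]\ge\E[c^{|W|}]\ge c^{\varphi_0(S)},\qquad c\in(0,1).
\]
The left side tends to $0$ uniformly as $|S|\to\infty$, by Chebyshev's inequality. Indeed, the events $\{\lr{\V_L^{u''}}{x}{\infty}\}$ have positive probability by Lemma~\ref{l:osss}, and their covariances vanish at large distance because they can be approximated by local events.
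\end{proof}

\subsection{Squaring}
Set $C_1=2C_0+4$.

\begin{lem}\label{l:square}
There is $c_1\in(0,1)$ such that, if $\ell\ge C$, $\Delta>0$, $p+2\Delta\le\bar p$ and $c_1\Delta^4\psi_p(\ell)\ge1$, then
\[
\psi_{p+2\Delta}(\ell^{C_1})\ge c_1\Delta^4\,\psi_p(\ell)^2.
\]
\end{lem}

\begin{proof}
Write $\psi=\psi_p(\ell)$ and $k=\lfloor\theta\Delta\psi/(4|B_\rho|)\rfloor$. If $c_1$ is small, then $k\ge1$ and $c\Delta\psi\le k\le C\ell$.

\emph{Step 1: a distant site touches a set many times.} Let $O$ have finite complement, and let $z$ be at distance more than $2\ell$ from $O$. Let $\cC_z$ be the cluster of $z$ in $\omega^O$, and put $\tau=|\cC_z\cap N(O)|$. We claim that
\begin{equation}\label{e:many}
\P_{p+\Delta}[\tau\ge k]\ge\theta/2.
\end{equation}
Let $s\in[p,p+\Delta]$. Condition on $\cC_z=S$, for a set $S$ with $1\le\tau<k$. This set has diameter at least $\ell$. Suppose that $y\in N(S)\setminus O$ is connected to infinity in $\omega^S$. By (F2), $y$ is connected in $\omega^{S\cup O}$ to a site of $N(O)\setminus S$. So adding a link from $S$ to $y$ increases $\tau$. Also $|N(S)\cap O|\le|B_\rho|k\le\psi/2$. By (F1) and \eqref{e:russo2},
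\[
\frac d{ds}\E_s[\tau\wedge k]\ge\frac\psi2\,\P_s[1\le\tau<k]\ge\frac\psi2\big(\theta-\P_{p+\Delta}[\tau\ge k]\big),
\]
where $\P_s[\tau\ge1]\ge\theta$ comes from (F2). The integral of the left side is at most $k\le\theta\Delta\psi/4$. This proves \eqref{e:many}.

\emph{Step 2: the derivative counts pairs of touches.} Let $S$ be a set as in the definition of $\psi_{p+2\Delta}(\ell^{C_1})$, and let $\Lambda$ be a box containing $S\cup N(S)$. Let $X$ be the cluster of $\Lambda^c$ in $\omega^S$, and put $F=|X\cap N(S)|$. Then $\E_s[F]$ decreases to $\varphi_s(S)$ as $\Lambda$ increases to $\Z^d$.

Let $s\in[p+\Delta,p+2\Delta]$. For a fixed value of $X$, put
\[
O=S\cup X,\qquad N_S=N(S)\setminus X,\qquad N_X=N(X)\setminus S,
\]
so that $N(O)=N_S\cup N_X$. Adding a link from $X$ to $x\in N_X$ attaches the whole cluster of $x$ in $\omega^O$ to $X$. By (F1) and \eqref{e:russo2},
\begin{equation}\label{e:pairs}
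\frac d{ds}\E_s[F]\ge\E_s[\Sigma(X)],\qquad\Sigma(X)=\sum_{x\in N_X}\sum_{y\in N_S}\P_s[\lr{\omega^O}{x}{y}].
\end{equation}
In $\Sigma(X)$, and in Step 3, the set $O$ is treated as deterministic.

\emph{Step 3: midpoints.} Put $q=\frac12(2\ell)^{-C_0}\le\theta/4$. For $Y\in\{S,X\}$, say that $z\notin O$ has \emph{type} $Y$ if
\begin{equation}\label{e:type}
\P_s[|\cC_z\cap N_Y|\ge k/2]\ge\theta/4\qquad\text{or}\qquad\P_s[\cC_z\cap N_Y\cap B(z,4\ell)\ne\emptyset]\ge q.
\end{equation}
Every $z\notin O$ has at least one type. This follows from \eqref{e:many} if $z$ is at distance more than $2\ell$ from $O$. Otherwise it follows from Lemma~\ref{l:two}, applied to $\V_L^{u'}$, and from (F2).

Let $n=\ell^{2C_0+2}$. The set $S$ contains $n$ sites whose values in one coordinate are pairwise at least $10\ell$ apart. From each of them draw a half-line, all in the same other coordinate direction. On each half-line, consider the sites strictly between the first site of $X$ and the last site of $S$ before it. This segment is empty for at most $F$ of the half-lines. A nonempty segment avoids $O$, starts in $N_S$ and ends in $N_X$. So it contains equal or consecutive sites $z$ and $z'$ of types $S$ and $X$.

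Apply the Harris inequality to the two events in \eqref{e:type} that give $z$ and $z'$ their types, and to the presence of the link $\{z,z'\}$ if $z\ne z'$. This link has probability $s\ge\Delta$. If both types come from the first alternative, we get $\Sigma(X)\ge\Delta(\theta/4)^2(k/2)^2$. Otherwise, the pairs $(x,y)$ with $x$ or $y$ within distance $4\ell$ of the half-line contribute at least $\Delta q^2$ to $\Sigma(X)$. A pair is counted in this way for at most two half-lines. Since $q^2n\ge c\ell^2\ge ck^2$, we conclude that
\[
\Sigma(X)\ge c\Delta k^2\quad\text{whenever }F\le n/2.
\]

If $\E_{p+2\Delta}[F]\le n/4$, then $\P_s[F\le n/2]\ge1/2$ throughout our interval of $s$. Integrating \eqref{e:pairs} gives $\E_{p+2\Delta}[F]\ge c\Delta^2k^2$. If $\E_{p+2\Delta}[F]>n/4$, the same bound holds because $n\ge ck^2$. It remains to let $\Lambda$ increase to $\Z^d$ and to use $k\ge c\Delta\psi$.
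\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fixed}]
Let $\Delta_i=2^{-i}\bar p/8$, $p_0=0$, $p_{i+1}=p_i+2\Delta_i$ and $\ell_{i+1}=\ell_i^{C_1}$. Put $Q_i=c_1\Delta_i^4\psi_{p_i}(\ell_i)/16$. By Lemma~\ref{l:start}, we can choose $\ell_0\ge C$ with $Q_0\ge2$. Lemma~\ref{l:square} then gives $Q_{i+1}\ge Q_i^2$ for all $i$. Therefore
\[
\psi_{\bar p/2}(\ell_i)\ge2^{2^i},\qquad\text{while}\qquad\log\ell_i=C_1^i\log\ell_0.
\]
We finish with a differential inequality as in \cite{DT}. Let $\Lambda\supset B_r$ be a box. Conditioning on the cluster of $B_r$ in $\omega$ and using (F1) and \eqref{e:russo2}, we get
\[
\frac d{dp}\P_p[\lr{\omega}{B_r}{\Lambda^c}]\ge\psi_p(r)\,\P_p[\nlr{\omega}{B_r}{\Lambda^c}].
\]
Hence $\P_{\bar p}[\nlr{\omega}{B_r}{\infty}]\le\exp(-\frac{\bar p}2\psi_{\bar p/2}(r))$. Take $r=\ell_i$ and use \eqref{e:dom}.
\end{proof}

\section{Strong percolation}\label{s:strong}

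We now prove Proposition~\ref{p:B}. Fix $\hat u<u_{**}$ satisfying \eqref{e:nocut}. For $\V\subset\V'$, let $\mathrm U_R(\V,\V')$ be the event that any two paths of diameter at least $\sqrt R$ in $\V\cap B_R$ are connected in $\V'\cap B_{2R}$. This event is decreasing in $\V$ and increasing in $\V'$, so Theorem~\ref{t:coupling}~ii) applies to it.

\subsection{Uniqueness at one scale}
We start with walks of length $r$, which can be deleted locally.

\begin{lem}\label{l:seed}
Let $0<v<u<\hat u$. There is an integer $a\ge4$ such that, with $n=r^a$ and $R=(4n)^2$,
\[
\limsup_{r\to\infty}\P[\mathrm U_R(\V_r^u,\V_r^v)]=1.
\]
\end{lem}

\begin{proof}
\emph{Step 1: the configuration at level $u$.} Every path with $r$ steps is active at level $t$ with the same probability $p_t$, and $p_{t'}/p_t\to t'/t$ as $r\to\infty$. Fix $u'\in(u,\hat u)$. By Lemma~\ref{l:two} and Theorem~\ref{t:coupling}~i), two given sites of $B_{2r}$ are connected in $\V_r^{u'}\cap B_{4r}$ with probability at least $r^{-C}$.

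Call $z\in r\Z^d$ \emph{cheap} if any two sites of $B(z,2r)$ can be connected inside $B(z,4r)$ by deactivating at most $s$ of the paths active at level $u$. Take $s=\lceil C(u,u')\log r\rceil$. By Lemma~\ref{l:tal} and a union bound over pairs of sites, $z$ is cheap with probability tending to one. Cheapness depends only on paths contained in $B(z,5r)$.

Call a path \emph{red} if it is active at level $u$ but not at level $v$. Given the paths active at level $u$, they are red independently with probability $1-p_v/p_u$. Choose $a\ge4$ such that, for large $r$,
\begin{equation}\label{e:red}
(1-p_v/p_u)^s\ge r^{4-a}.
\end{equation}
Let $K=2a(d+1)$, and let $r\to\infty$ along the sequence provided by \eqref{e:nocut}. With probability tending to one, the following two properties hold.
\begin{itemize}
\item[(G1)] For every $x\in B_{2R}$, some path $\gamma_x$ in $\V_r^u\cap B(x,4n)$ joins $B(x,r)$ to $\partial B(x,4n)$.
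\item[(G2)] The cheap sites satisfy the conclusion of Lemma~\ref{l:peierls} on the lattice $r\Z^d$, with $\ell=r$ and $M=R$ in the units of that lattice.
\end{itemize}
For (G1), use \eqref{e:nocut}, Theorem~\ref{t:coupling}~i) and a union bound. We now condition on a configuration at level $u$ with these two properties, so that only the colors are random.

\emph{Step 2: halving.} Call a cluster of $\V_r^u\cap B_{2n}$ \emph{long} if it meets $\partial B_{2n}$. We show that, outside an event of probability $Cn^{d}e^{-r}$,
\begin{equation}\label{e:local}
\text{all long clusters that meet $B_n$ are connected in $\V^v_r\cap B_{2n}$.}
\end{equation}
Let $J=\lceil\log_2|\partial B_{2n}|\rceil$ and $n_i=2n-i\lfloor n/J\rfloor$ for $0\le i\le J$. Let $\mathcal W_i$ be the vacant set in $B_{2n}$ after deactivating the red paths contained in $B_{2n}\setminus B_{n_i}$. Let $N_i$ be the number of clusters of $\mathcal W_i$ that contain a long cluster meeting $B_{n_i}$. Since $N_0\le2^J$, it suffices to show that
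\begin{equation}\label{e:halve}
\P[N_i>\max\{1,N_{i-1}/2\}]\le2^Je^{-r},\qquad1\le i\le J.
\end{equation}

Condition on the colors used to define $\mathcal W_{i-1}$. If all long clusters meeting $B_{n_i}$ lie in one cluster of $\mathcal W_{i-1}$, then $N_i\le1$. Otherwise, let $\mathcal K$ be any cluster of $\mathcal W_{i-1}$ that contains such a long cluster $S$. There is another such long cluster $S'$ outside $\mathcal K$. Both cross the annulus $B_{n_{i-1}}\setminus B_{n_i}$.

Let $h$ be a multiple of $4r^2$ in $[n_i+2r^2,n_{i-1}-2r^2]$. There are at least $n/r^3$ choices. The sites $z\in r\Z^d$ for which $B(z,r)$ meets $S$ form a connected subset of $r\Z^d$ of diameter at least $r$, in lattice units. The same holds for $S'$. Both subsets meet the connected set $r\Z^d\cap\partial B_h$. By (G2), they are joined by a path of cheap sites within distance $r^2$ of $\partial B_h$. By (G1), every box $B(z,r)$ along this path meets a long cluster. Take the last site $z_h$ on the path whose box meets a long cluster contained in $\mathcal K$. Then $B(z_h,2r)$ meets both $\mathcal K$ and another cluster counted by $N_{i-1}$.

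These two clusters merge in $\mathcal W_i$ if a certain set of at most $s$ paths in $B(z_h,5r)$ is entirely red. The boxes $B(z_h,5r)$ are disjoint and lie in $B_{n_{i-1}}\setminus B_{n_i}$, where no color has been revealed. By \eqref{e:red}, all the attempts fail with probability at most $(1-r^{4-a})^{n/r^3}\le e^{-r}$. If every $\mathcal K$ merges, then each cluster counted by $N_i$ contains at least two clusters counted by $N_{i-1}$. A union bound over $\mathcal K$ proves \eqref{e:halve}, and hence \eqref{e:local}.

\emph{Step 3: conclusion.} With probability tending to one, the translate of \eqref{e:local} holds around every $x\in B_R$. Then $\gamma_x$ and $\gamma_{x'}$ are connected in $\V_r^v\cap B_{2R}$ whenever $x,x'\in B_R$ are neighbors. A path in $\V^u_r\cap B_R$ of diameter at least $4n$ that starts at $x$ reaches $\partial B(x,2n)$, so it is connected to $\gamma_x$ as well.
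\end{proof}

\subsection{All scales}
Paths of diameter $\sqrt R$ are easy to find. Let $0<t\le\hat u$ and $R\ge C(\hat u)$, and let $\pi$ have a scale in $[\sqrt R/2,\sqrt R]$. Then, for $\V=\V_\pi^t$ and for $\V=\V^t$,
\begin{equation}\label{e:exist}
\P[\V\cap B_{R/20}\text{ contains a path of diameter at least }\sqrt R]\ge1-e^{-R^c}.
\end{equation}
Indeed, fix $t'\in(\hat u,u_{**})$. By Theorem~\ref{t:coupling}~i), $\V^{t'}_\pi$ crosses an annulus of radii $\lceil\sqrt R\rceil$ and $2\lceil\sqrt R\rceil$ with probability bounded below. There are $c\sqrt R$ independent such annuli in $B_{R/20}$. This gives \eqref{e:exist} for $\V^{t'}_\pi$. Monotonicity and a second use of Theorem~\ref{t:coupling}~i) give both cases.

\begin{proof}[Proof of Proposition~\ref{p:B}]
Let $0<v<u<\hat u$, and apply Lemma~\ref{l:seed} to two levels strictly between $v$ and $u$. Take a large $r$ along which the probability there is close to one, and call the corresponding radius $R_0$. Put $R_{i+1}=R_i^4$. Let $\pi_0$ be the point mass at $r$ and $\pi_{k+1}=\pi_k^-$. Choose $k_i$ with $2^{k_i}r\in(\sqrt{R_i}/2,\sqrt{R_i}]$, and abbreviate $\V_{(i)}^t=\V^t_{\pi_{k_i}}$. We construct levels $v<v_i<u_i<u$ such that
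\begin{equation}\label{e:ind}
\P[\mathrm U_{R_i}(\V_{(i)}^{u_i},\V_{(i)}^{v_i})]\ge1-\eps_0/2.
\end{equation}
For $i=0$ this follows from Lemma~\ref{l:seed} and Theorem~\ref{t:coupling}~ii).

Assume \eqref{e:ind}. Call $z\in(R_i/2)\Z^d$ \emph{good} if the translate by $z$ of the event in \eqref{e:ind} occurs and $\V_{(i)}^{u_i}\cap B(z,R_i/2)$ contains a path of diameter at least $\sqrt{R_i}$. By \eqref{e:exist}, Lemma~\ref{l:peierls} applies to the good sites. The paths attached to neighboring good sites $z,z'$ are connected in $\V_{(i)}^{v_i}\cap B(z,2R_i)$. Any path in $\V_{(i)}^{u_i}$ that meets $B(z,R_i/2)$ and leaves $B(z,R_i)$ is connected to them too.

Let $R\in[R_i^4,R_i^{16}]$. Given two paths of diameter at least $\sqrt R$ in $B_R$, apply Lemma~\ref{l:peierls}, with $\ell=R_i$, to the two sets of sites $z$ for which $B(z,R_i/2)$ meets them. The resulting path of good sites stays in $B_{R+R_i^2}$. This gives
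\[
\P[\mathrm U_R(\V_{(i)}^{u_i},\V_{(i)}^{v_i})]\ge1-CR^de^{-R_i}.
\]
Put $u_{i+1}=u_i+R_i^{-c}$ and $v_{i+1}=v_i-R_i^{-c}$. By Theorem~\ref{t:coupling}~ii), for every $k$ with $k_i\le k\le\infty$,
\[
\P[\mathrm U_R(\V_{\pi_k}^{u_{i+1}},\V_{\pi_k}^{v_{i+1}})]\ge1-e^{-R^c},
\]
with $c=c(d)$. The choice $k=k_{i+1}$, $R=R_{i+1}$ continues the induction. The levels stay in $(v,u)$ if $r$ is large. The choice $k=\infty$ yields
\begin{equation}\label{e:final}
\P[\mathrm U_R(\V^u,\V^v)]\ge1-e^{-R^c}\qquad\text{for all }R\ge R_1.
\end{equation}

For $R\ge100$, the event in \eqref{e:final} implies $\mathrm{Unique}(R,u,v)$. For $\mathrm{Exist}(R,u)$, choose $u'\in(u,\hat u)$. Apply \eqref{e:exist} at level $u'$ around the two points $\pm\lfloor R/4\rfloor e_1$, and apply \eqref{e:final} to the levels $u<u'$ at radius $\lfloor R/2\rfloor$. With probability at least $1-e^{-R^c}$ for large $R$, this produces two paths at distance at least $R/5$ that are connected in $\V^u\cap B_R$. The remaining values of $R$ are absorbed in the constant $C(d,u,v)$.
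\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991).

\bibitem{BS} I.~Benjamini and A.-S.~Sznitman. Giant component and vacant set for random walk on a discrete torus. \emph{J. Eur. Math. Soc.} 10 (2008).

\bibitem{BT} I.~Benjamini and V.~Tassion. Homogenization via sprinkling. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).

\bibitem{CT} J.~\v Cern\'y and A.~Teixeira. Random walks on torus and random interlacements: macroscopic coupling and phase transition. \emph{Ann. Appl. Probab.} 26 (2016).

\bibitem{Ch} X.~Chen. \emph{Random Walk Intersections: Large Deviations and Related Topics}. American Mathematical Society, 2010.

\bibitem{DERST} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.

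\bibitem{DRS} A.~Drewitz, B.~R\'ath and A.~Sapozhnikov. Local percolative properties of the vacant set of random interlacements with small intensity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 50 (2014).

\bibitem{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172 (2023).

\bibitem{RI1} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo and A.~Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.

\bibitem{RI2} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo and A.~Teixeira. A characterization of strong percolation via disconnection. arXiv:2308.07920.

\bibitem{RI3} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo and A.~Teixeira. Finite range interlacements and couplings. arXiv:2308.07303.

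\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).

\bibitem{DT} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016).

\bibitem{GRS} S.~Goswami, P.-F.~Rodriguez and Y.~Shulzhenko. Strong local uniqueness for the vacant set of random interlacements. arXiv:2503.14497.

\bibitem{GM} G.~R.~Grimmett and J.~M.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990).

\bibitem{HLPS} S.~Hern\'andez-Torres, X.~Li, E.~B.~Procaccia and D.~Shiraishi. Rotational invariance of chemical distance in low-intensity random interlacements. arXiv:2612.01051.

\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm and R.~Servedio. Every decision tree has an influential variable. In \emph{46th IEEE Symposium on Foundations of Computer Science}, 2005.

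\bibitem{PT} S.~Popov and A.~Teixeira. Soft local times and decoupling of random interlacements. \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{PRS} A.~Pr\'evost, P.-F.~Rodriguez and P.~Sousi. Phase transition for the late points of random walk. arXiv:2309.03192.

\bibitem{SS} V.~Sidoravicius and A.-S.~Sznitman. Percolation for the vacant set of random interlacements. \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem{Sz10} A.-S.~Sznitman. Vacant set of random interlacements and percolation. \emph{Ann. of Math.} 171 (2010).

\bibitem{Sz12} A.-S.~Sznitman. Decoupling inequalities and interlacement percolation on $G\times\Z$. \emph{Invent. Math.} 187 (2012).

\bibitem{Ta} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81 (1995).

\bibitem{Te} A.~Teixeira. On the uniqueness of the infinite cluster of the vacant set of random interlacements. \emph{Ann. Appl. Probab.} 19 (2009).

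\bibitem{TW} A.~Teixeira and D.~Windisch. On the fragmentation of a torus by random walk. \emph{Comm. Pure Appl. Math.} 64 (2011).

\bibitem{Ti} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).

\end{thebibliography}
\end{document}
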